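\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\kk{\mathfrak k}
\def\n{\mathfrak n}
\def\t{\mathfrak t}
\def\z{\mathfrak z}
\def\HH{\mathcal H}
\def\ad{\operatorname{ad}}
\def\ind{\operatorname{ind}}
\def\rk{\operatorname{rk}}
\def\gr{\operatorname{gr}}
\def\dem{\noindent{\it Proof. }}
\def\qed{\hfill\rule{.2cm}{.2cm}\medskip}
\def\rem{\noindent{\bf Remark} -- }

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{cor}{Corollary}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bf Index of a restricted Lie algebra and maximal dimension of its simple modules.}

\vspace{.8cm}
{\bf Abstract}
\end{center}
\begin{quotation}\footnotesize
The index of a Lie algebra $\g$ is the least dimension of a stabilizer for the coadjoint action. Let $\g$ be restricted, over an algebraically closed field of characteristic $p>0$, and let $M(\g)$ be the largest dimension of a simple $\g$-module. V.~Kac and B.~Weisfeiler conjectured in 1971 that
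$$M(\g)=p^{\frac12(\dim\g-\ind\g)}.$$
A.~Premet and S.~Skryabin proved the inequality $\geq$. We prove the equality for every restricted Lie algebra when $p=2$ or $p=3$. In arbitrary characteristic, we prove it for every simple restricted Lie algebra and for every restricted subalgebra of $\mathfrak{gl}_n$ with $n\leq p$. The missing inequality is reduced to a property of individual inner derivations of the enveloping algebra, which we then study through their Jordan blocks. The general case with $p\geq5$ is not settled here.
\end{quotation}

\section*{Introduction}

For a linear form $\lambda$ on a finite-dimensional Lie algebra $\g$, put $\g_\lambda=\{x\in\g\mid\lambda([x,\g])=0\}$. The index $\ind\g$ is the minimum of $\dim\g_\lambda$. It has been computed for many subalgebras of a complex semisimple Lie algebra $\g$. It equals $\rk\g$ for the centralizer $\g^\xi$ of a nilpotent element \cite{CM}. A.~Moreau's article \cite{Mo} is devoted to the formula $\ind\n(\g^\xi)=\rk\g-\dim\z(\g^\xi)$, proposed by D.~Panyushev \cite{Pa}, where $\n(\g^\xi)$ and $\z(\g^\xi)$ are the normalizer and the centre of $\g^\xi$. One reason to want such formulas is that the index measures the centre of the enveloping algebra. For an algebraic Lie algebra in characteristic zero, it is the transcendence degree of the centre of the enveloping skew field \cite{RV}. This paper concerns the corresponding statement in positive characteristic.

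From now on, $k$ is an algebraically closed field of characteristic $p>0$, and $\g$ is a finite-dimensional restricted Lie algebra over $k$, with $p$-map $x\mapsto x^{[p]}$. The simple $\g$-modules, restricted or not, have bounded dimension, and $M(\g)$ denotes the maximum. The first Kac--Weisfeiler conjecture \cite{VK} is the relation
\begin{equation}\tag{KW}
M(\g)=p^{\frac12(\dim\g-\ind\g)}.
\end{equation}
We prove three results.

\begin{thm}\label{T1}
If $p=2$ or $p=3$, every restricted Lie algebra satisfies {\rm(KW)}.
\end{thm}

\begin{thm}\label{T2}
Let $p$ be arbitrary. Suppose that, for all $\lambda$ in a dense subset of $\g^*$, every $p$-nilpotent element $a$ of $\g_\lambda$ satisfies $(\ad a)^p=0$. Then $\g$ satisfies {\rm(KW)}. In particular, {\rm(KW)} holds if $\dim\g\leq p$, or if $\g$ is a restricted subalgebra of $\mathfrak{gl}_n$ with $n\leq p$.
\end{thm}

\begin{thm}\label{T3}
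In every characteristic, a restricted Lie algebra which is simple as a Lie algebra satisfies {\rm(KW)}.
\end{thm}

Kac and Weisfeiler established (KW) for completely solvable Lie algebras, and H.~Strade \cite{St1} for solvable ones when $p>2$. Premet and Skryabin \cite{PSk} proved the inequality $\geq$ in general. They also proved the equality when some stabilizer $\g_\lambda$ is a torus. This condition covers the classical simple Lie algebras for $p\geq 5$, but many Lie algebras fail it. Further cases include the Poisson algebras \cite{Sk} and the centralizers in types $A$ and $C$ \cite{To1}. The index and the reduced enveloping algebras of the Melikian algebra are studied in the recent preprint \cite{Ma}. Without restrictedness the formula is false \cite{To2}.

The closest general result is due to B.~Martin, D.~Stewart and L.~Topley \cite{MST}. For each $n$ there is a bound $p_0(n)$ such that (KW) holds for the restricted subalgebras of $\mathfrak{gl}_n$ when $p>p_0(n)$. Their proof transfers information from characteristic zero. Ours stays in characteristic $p$, which is why it reaches the smallest primes and the algebras of Cartan type. Theorems \ref{T1} and \ref{T2} use no classification.

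Part 1 collects facts about the enveloping algebra and defines a property $(P)$ of an element of $\g$. In part 2 we show that (KW) follows from $(P)$ for the nilpotent elements of generic stabilizers. Part 3 proves $(P)$ when $(\ad a)^p=0$. This gives Theorem \ref{T2} and an application to centralizers and their normalizers. In part 4, an induction removes the hypothesis $(\ad a)^p=0$ for $p\leq3$. Part 5 checks the hypothesis of Theorem \ref{T2} for the simple Lie algebras with $p\geq5$.

\section{Preliminary results.}

General facts on restricted Lie algebras may be found in \cite{SF}. Put $d=\dim\g$. Let $U$ be the enveloping algebra of $\g$, with its usual filtration $(U_j)$. Let $S=\bigoplus S^j$ be the symmetric algebra, viewed as the algebra of polynomial functions on $\g^*$, and let $\sigma_j:U_j\to S^j$ be the symbol map.

Let $Z$ be the centre of $U$. The elements $x^p-x^{[p]}$, $x\in\g$, generate a polynomial subalgebra $Z_p$ of $Z$ in $d$ variables, and $U$ is free of rank $p^d$ over $Z_p$. The graded algebra $\gr Z_p$ is the algebra $S_p$ of $p$-th powers in $S$. By a theorem of H.~Zassenhaus \cite{Za}, the rank of $U$ over $Z$ is $M(\g)^2$. Hence:

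\begin{prop}\label{zass}
One has $M(\g)^2\cdot\rk_{Z_p}Z=p^d$. Thus {\rm(KW)} is equivalent to $\rk_{Z_p}Z=p^{\ind\g}$.
\end{prop}

\begin{lemma}\label{rank}
Let $N$ be a $Z_p$-submodule of a finite direct sum of copies of $U$, with the induced filtration $(N_j)$. Then $\rk_{Z_p}N=\rk_{S_p}\gr N$.
\end{lemma}

\dem Elements whose leading symbols are independent over $S_p$ are independent over $Z_p$. This gives the inequality $\geq$.

Put $h(j)=\dim(Z_p\cap U_j)$, so that $h(j)\sim(j/p)^d/d!$. The graded $S_p$-module $\gr N$ is finitely generated, so $\dim N_j/h(j)$ tends to its rank. If $N$ contains $m$ independent elements, all in $N_{j_0}$, then $\dim N_j\geq m\,h(j-j_0)$. This gives the inequality $\leq$. \qed

The formula in the next proof is due to A.~Mil'ner \cite{Mi}, who introduced it in his work on the same conjecture. E.~Friedlander and B.~Parshall \cite{FP} used it to identify $U$ with $S$ when $\g$ is a direct summand of the $\g$-module $U$. We apply it to one derivation at a time.

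\begin{lemma}\label{milner}
Let $a\in\g$. Let $f$ be a linear form on $U$ which vanishes on $[a,U]$, and let $\lambda$ be its restriction to $\g$. Then $\sigma_j(w)(\lambda)=0$ for every $w\in[a,U]\cap U_j$.
\end{lemma}

\dem For $x_1,\dots,x_m\in\g$ and a subset $B$ of $\{1,\dots,m\}$, let $x_B\in U$ be the product of the $x_i$, $i\in B$, in increasing order. Put
$$\tau(x_1\otimes\cdots\otimes x_m)=\sum f(x_{B_1})\cdots f(x_{B_j}),$$
where the sum runs over the unordered partitions of $\{1,\dots,m\}$ into $j$ nonempty blocks.

Exchange $x_i$ and $x_{i+1}$. The total contribution of the partitions which separate $i$ from $i+1$ is unchanged. The difference between the other contributions is the value of $\tau$ on the tensor in which $x_i\otimes x_{i+1}$ is replaced by $[x_i,x_{i+1}]$. So $\tau$ defines a linear form on $U$.

By the Leibniz rule, $\tau$ vanishes on $[a,U]$. It vanishes on $U_{j-1}$, and $\tau(x_1\cdots x_j)=\lambda(x_1)\cdots\lambda(x_j)$. Hence $\tau(w)=\sigma_j(w)(\lambda)$ for $w\in U_j$. \qed

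\begin{defi}
An element $a$ of $\g$ has property $(P)$ if $\g\cap[a,U]=[a,\g]$.
\end{defi}

Suppose that $a$ has property $(P)$ and belongs to $\g_\lambda$. Then $\lambda$ vanishes on $\g\cap[a,U]$, so it extends to a linear form on $U$ vanishing on $[a,U]$. The conclusion of Lemma \ref{milner} therefore holds for $a$ and $\lambda$.

\section{Reminders on the index and reduction to property $(P)$.}

Put $r=\ind\g$, and let $K$ be the fraction field of $S$. For a basis $x_1,\dots,x_d$ of $\g$, the matrix $([x_i,x_j])$ has rank $d-r$ over $K$. The adjoint action extends to an action of $\g$ on $K$ by derivations, written $x\cdot F$. These derivations span a $K$-subspace $\mathfrak d$ of $\operatorname{Der}K$ of dimension $d-r$.

The space $\mathfrak d$ is closed under brackets. It is also closed under $p$-th powers, by Jacobson's formula for the $p$-th power of a sum and Hochschild's formula for the $p$-th power of a multiple of a derivation. Let $L\supset K^p$ be the field of $\g$-invariants in $K$. Jacobson's Galois correspondence \cite[Ch.~IV, \S8]{Ja} gives
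$$\mathfrak d=\operatorname{Der}_LK,\qquad [K:L]=p^{d-r},\qquad [L:K^p]=p^r.$$
The next lemma is a form of Cartier's descent \cite{Ca}.

\begin{lemma}\label{cartier}
Let $c:\g\to K$ be a linear map such that
\begin{equation}\label{cocycle}
c([x,y])=x\cdot c(y)-y\cdot c(x),\qquad c(x^{[p]})=x^{p-1}\cdot c(x).
\end{equation}
Suppose that $\sum\varphi_ic(x_i)=0$ for all $\varphi_1,\dots,\varphi_d\in K$ such that the derivation $\sum\varphi_i\ad x_i$ is zero. Then there is $F\in K$ with $c(x)=x\cdot F$ for all $x\in\g$.
\end{lemma}

\dem By hypothesis, $c$ induces a $K$-linear form on $\mathfrak d$, still denoted by $c$. For $\partial\in\mathfrak d$, define an operator on a two-dimensional space $K\oplus Ke$ by
$$\nabla_\partial(\varphi+\psi e)=\partial\varphi+\psi\,c(\partial)+(\partial\psi)e.$$
The relations (\ref{cocycle}) say that $x\mapsto\nabla_{\ad x}$ is a restricted representation. By the same two formulas as above, the $K$-span of these operators is closed under brackets and $p$-th powers. This span is the set of all $\nabla_\partial$, and $\nabla_\partial$ is determined by its restriction $\partial$ to $K$. So $\partial\mapsto\nabla_\partial$ preserves brackets and $p$-th powers.

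Choose a $p$-basis $(y_i)$ of $K$ over $L$, and put $\nabla_i=\nabla_{\partial/\partial y_i}$. The $\nabla_i$ commute and $\nabla_i^p=0$. Hence the vector
$$\prod_i\Big(\sum_{j=0}^{p-1}\frac{(-y_i)^j}{j!}\nabla_i^j\Big)e$$
is killed by every $\nabla_i$. It has the form $e-F$ with $F\in K$, and then $c(\partial)=\partial F$ for all $\partial\in\mathfrak d$. \qed

\begin{prop}\label{reduction}
Suppose that, for all $\lambda$ in a dense subset $\Omega$ of $\g^*$, every $p$-nilpotent element of $\g_\lambda$ has property $(P)$. Then $\g$ satisfies {\rm(KW)}.
\end{prop}

\dem Define $\delta:U\to\operatorname{Hom}(\g,U)$ by $\delta(u)(x)=[x,u]$. This map is $Z_p$-linear with kernel $Z$. Let $N$ be its image. By Proposition \ref{zass} and Lemma \ref{rank}, it suffices to show that $\gr N$ has rank $p^d-p^r$ over $S_p$.

Define $\delta_0:K\to\operatorname{Hom}(\g,K)$ by $\delta_0(F)(x)=x\cdot F$. This map is $K^p$-linear with kernel $L$. So its image has dimension $p^d-p^r$ over $K^p$, and it is spanned by $\delta_0(S)$. Taking symbols gives $\delta_0(S)\subset\gr N$. It remains to prove that $\gr N\subset\delta_0(K)$.

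A homogeneous element $c$ of $\gr N$ is given by $c(x)=\sigma_j([x,u])$, for some $u\in U$ with $[\g,u]\subset U_j$. The degree of $u$ may be larger than $j$. The map $x\mapsto[x,u]$ satisfies the relations (\ref{cocycle}), hence so does $c$. We claim that
\begin{equation}\label{vanish}
c(a)(\lambda)=0\qquad\text{for all }\lambda\in\Omega\text{ and }a\in\g_\lambda.
\end{equation}
If $a$ is $p$-nilpotent, this follows from property $(P)$ and Lemma \ref{milner}. If $a=b^{[p]}$ with $b\in\g_\lambda$, then $c(a)=b^{p-1}\cdot c(b)$ lies in the ideal generated by $[b,\g]$, so it vanishes at $\lambda$. By the Jordan decomposition, the restricted Lie algebra $\g_\lambda$ is spanned by elements of these two kinds. This proves (\ref{vanish}).

Now suppose that $\sum\varphi_i\ad x_i=0$. After clearing denominators, we may assume that $\varphi_i\in S$. Then $\sum\varphi_i(\lambda)x_i$ belongs to $\g_\lambda$ for every $\lambda$. By (\ref{vanish}), the polynomial $\sum\varphi_ic(x_i)$ vanishes on $\Omega$, so it is zero. Lemma \ref{cartier} gives $c\in\delta_0(K)$. \qed

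\section{Proof of Theorem \ref{T2}.}

In this part, a module is a module over $R=k[D]/(D^p)$, and $D$ acts on tensor products by the Leibniz rule. Free, projective and injective modules coincide. The tensor product of a free module with any module is free. For $1\leq j\leq p$, let $J_j$ be the Jordan block of size $j$, with basis $u,Du,\dots,D^{j-1}u$. The following lemma is the analogue for $R$ of a periodicity theorem of G.~Almkvist and R.~Fossum for $\mathbb Z/p$ \cite{AF}.

\begin{lemma}\label{sym}
Let $B=S(J_j)/(u^p)$. The homogeneous component $B_n$ is free for $n>p-j$. Consequently, if $n=qp+s$ with $0\leq s<p$, then
$$S^n(J_j)=u^{qp}S^s(J_j)\oplus(\text{a free module}),$$
and $S^s(J_j)$ is itself free if $s>p-j$.
\end{lemma}

\dem First let $j=p$, and put $V=J_p$. For $0<i<p$, the module $\Lambda^iV$ is a direct summand of $V^{\otimes i}$, so it is free. The module $\Lambda^pV$ is trivial. The Koszul complex of $B$ has homology only in internal degrees $0$ and $p$. So for $n\neq0,p$ there is an exact sequence
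$$0\to B_{n-p}\to\Lambda^{p-1}V\otimes B_{n-p+1}\to\cdots\to V\otimes B_{n-1}\to B_n\to0$$
whose middle terms are free. Thus $B_n$ is free as soon as $B_{n-p}$ is free or zero. It remains to treat $n=p$.

The Koszul complex of $S(V)$ in degree $p$ is an exact sequence which begins with $k$, ends with $S^p(V)$, and has $p-1$ free terms in between. Up to free summands, the cokernel of an embedding of $J_i$ in a free module is $J_{p-i}$. Hence $S^p(V)$ is the sum of $k$ and a free module. The line $ku^p$ is a direct summand of $S^p(V)$, because the coefficient of $u^p$ vanishes on the image of $D$. By the Krull--Schmidt theorem, $B_p$ is free.

For $j\geq2$, the element $D^{j-1}u$ is invariant and is not a zero divisor in $B$. The quotient by it is the algebra $B'$ attached to $J_{j-1}$. The exact sequences $0\to B_{n-1}\to B_n\to B'_n\to0$ give the first assertion by descending induction on $j$.

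In particular, for $n\geq p$ the submodule $u^pS^{n-p}(J_j)$ of $S^n(J_j)$ has a free complement. The decomposition follows by induction on $q$. Finally, $S^s(J_j)=B_s$ for $s<p$. \qed

\begin{prop}\label{split}
Let $a\in\g$ satisfy $(\ad a)^p=0$. There is a filtered linear isomorphism $\beta:S\to U$ which commutes with $\ad a$, induces the identity of $S=\gr U$, and is the identity on $\g$. In particular, $a$ has property $(P)$.
\end{prop}

\dem Let $D=\ad a$, and decompose $\g$ into Jordan blocks $V_1,\dots,V_m$ with generators $u_1,\dots,u_m$. We define $\beta_i:S(V_i)\to U$ on the summands of $S^n(V_i)$ given by Lemma \ref{sym}. For $F\in S^s(V_i)$ with $s<p$, put
$$\beta_i(u_i^{qp}F)=(u_i^p-u_i^{[p]})^q\operatorname{sym}(F),$$
where $\operatorname{sym}$ is the symmetrization map, which is defined in degrees less than $p$. This commutes with $D$, since $u_i^p-u_i^{[p]}$ is central. On the free summand, take any $D$-equivariant lifting through $\sigma_n:U_n\to S^n$.

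The map $\beta(F_1\cdots F_m)=\beta_1(F_1)\cdots\beta_m(F_m)$, for $F_i\in S(V_i)$, has the required properties. It shows that $\g$ has a $D$-stable complement in $U$, and this implies $(P)$. \qed

Propositions \ref{reduction} and \ref{split} give the first assertion of Theorem \ref{T2}. If $\dim\g\leq p$, every nilpotent endomorphism of $\g$ has zero $p$-th power. If $\g\subset\mathfrak{gl}_n$ with $n\leq p$, every $p$-nilpotent element satisfies $a^{[p]}=0$. This proves Theorem \ref{T2}.

We can now return to the algebras considered in \cite{Pa,Mo}.

\begin{cor}
{\rm1)} Let $\g$ be the Lie algebra of a simple algebraic group whose Coxeter number is at most $p$. Every restricted subalgebra of $\g$ satisfies {\rm(KW)}. In particular, so does every normalizer $\n(\g^\xi)$.

{\rm2)} Suppose that $\g$ has a representation with nondegenerate trace form. Then every centralizer $\g^\xi$ satisfies {\rm(KW)}.
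\end{cor}

\dem 1) A $p$-nilpotent element $a$ is conjugate to a sum of positive root vectors. Then $a^{[p]}$ is conjugate to a sum of root vectors of height at least $p$, so it is zero. Apply Theorem \ref{T2}.

2) Let $V$ be the representation. Define $\pi:U\to\g$ by $\operatorname{tr}_V(\pi(u)y)=\operatorname{tr}_V(uy)$ for all $y\in\g$. This is a $\g$-equivariant projection. It commutes with $\ad\xi$, so it maps $U(\g^\xi)$ onto $\g^\xi$. Hence every element of $\g^\xi$ has property $(P)$ in $\g^\xi$. Apply Proposition \ref{reduction}. \qed

\section{Study of property $(P)$ and proof of Theorem \ref{T1}.}

In this part $p=2$ or $p=3$. We use the semisimplification functor $\Phi$ of the category of $k[E]/(E^p)$-modules. See \cite{EO} for the general construction, and \cite{Ka} for this category and its use in building Lie superalgebras. For these two primes, $\Phi$ is a $k$-linear symmetric monoidal functor to the category of super vector spaces, and it commutes with direct sums. It sends $J_1$ to an even line and $J_p$ to zero. When $p=3$, it sends $J_2$ to an odd line. The even part of $\Phi(V)$ is
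$$V^E/(V^E\cap EV),\qquad\text{where }V^E=\ker E,$$
and on even parts the monoidal structure is induced by $V^E\otimes W^E\to(V\otimes W)^E$. For $p=2$, the functor is simply the homology of $E$.

We remove the odd part by a polar decomposition. It imitates the decomposition of a group of odd order under an involution \cite{Gl}.

\begin{lemma}\label{polar}
Let $p$ be odd. Let $\HH$ be a cocommutative Hopf superalgebra with an exhaustive Hopf filtration $k=\HH_0\subset\HH_1\subset\cdots$. There is a coalgebra endomorphism $\rho$ of $\HH$ with the following properties:
\begin{itemize}
\item[1)] its image consists of even elements;
\item[2)] it is the identity on every subcoalgebra consisting of even elements;
\item[3)] it commutes with every even operator which is both a derivation and a coderivation.
\end{itemize}
\end{lemma}

\dem The even coalgebra endomorphisms of $\HH$ form a group under convolution $*$. Its unit $\varepsilon$ is given by the counit. All powers below are convolution powers. For $f$ in this group, $f^{p^m}-\varepsilon=(f-\varepsilon)^{p^m}$ vanishes on $\HH_j$ when $p^m>j$.

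Let $\theta$ be the parity automorphism of $\HH$. Left composition with $\theta$ is an automorphism of the group, which exchanges $\theta$ and $\mathrm{id}$. So $f=\theta^{-1}*\mathrm{id}$ satisfies $\theta\circ f=f^{-1}$. On each $\HH_j$, the maps $f^{(p^m+1)/2}$ do not depend on $m$ for large $m$. They define an element $s$ of the group with $s^2=f$ and $\theta\circ s=s^{-1}$. Put $\rho=\mathrm{id}*s^{-1}$. Then
$$\theta\circ\rho=\theta*s=\theta*f*s^{-1}=\rho,$$
which is 1). On an even subcoalgebra, $\theta$ agrees with $\mathrm{id}$, so $f$ and $s$ agree with $\varepsilon$. This gives 2). An operator as in 3) commutes with $\mathrm{id}$ and $\theta$, hence with their convolution products. On each $\HH_j$, the map $\rho$ is such a product. \qed

\begin{prop}\label{small}
If $p\leq3$, every $a\in\g$ such that $\ad a$ is nilpotent has property $(P)$.
\end{prop}

\dem Let $D=\ad a$, and let $e\geq0$ be minimal such that $D^{p^{e+1}}=0$. We argue by induction on $e$, for all restricted Lie algebras at once. The case $e=0$ is Proposition \ref{split}. Let $e\geq1$, and put
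$$b=a^{[p]^e},\qquad E=\ad b=D^{p^e},\qquad \g_0=\g^b/(\g^b\cap[b,\g]).$$
The Lie algebra $\g_0$ is a quotient of the restricted Lie algebra $\g^b$. So $p$-th powers of its inner derivations are inner, and it admits a $p$-map by Jacobson's criterion. The class $\bar a$ of $a$ satisfies $(\ad\bar a)^{p^e}=0$. By induction, $\bar a$ has property $(P)$ in $\g_0$.

We shall construct a $D$-equivariant linear map
\begin{equation}\label{pi}
\pi:U^E\to U(\g_0)\qquad\text{extending the projection }\g^b\to\g_0.
\end{equation}
Since $E^p=0$, we can form $\HH=\Phi(U)$. This is a cocommutative Hopf superalgebra, on which $D$ acts as an even derivation and coderivation. The natural map $U^E\to\HH$ is a $D$-equivariant algebra homomorphism. By Proposition \ref{split} applied to $b$, the filtration of $U$ splits over $k[E]$. Hence the $\Phi(U_j)$ form a Hopf filtration of $\HH$, and $\gr\HH=\Phi(S)$ as Hopf superalgebras.

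Decompose $\g$ into Jordan blocks for $E$. The blocks of size one give a basis of $\g_0$. Let $u_1,\dots,u_m$ be generators of the other blocks. By Lemma \ref{sym}, up to free summands, $S(J_p)$ is $k[u^p]$. When $p=3$, up to free summands, $S(J_2)$ is $k[u^3]\otimes(k\oplus J_2)$. Since $\Phi$ is monoidal,
$$\gr\HH=S(\g_0)\otimes k[u_1^p,\dots,u_m^p]\otimes\Lambda(\g_1),$$
where $\g_1$ is the odd part of $\Phi(\g)$ and all the generators are primitive.

The elements $z_i=u_i^p-u_i^{[p]}$ are central, primitive and killed by $D$. The description of $\gr\HH$ shows that they generate, together with $\g_0$, a Hopf subalgebra
$$\HH^+\simeq U(\g_0)\otimes k[z_1,\dots,z_m]$$
of $\HH$, consisting of even elements.

If $p=2$, then $\HH=\HH^+$ and we put $\rho=\mathrm{id}$. If $p=3$, let $\rho$ be given by Lemma \ref{polar}. Its image $C$ is an even subcoalgebra containing $\HH^+$. The even subcoalgebra $\gr C$ is stable under the partial derivatives with respect to the odd generators, so these derivatives vanish on it. Thus $\gr C\subset\gr\HH^+$, and $C=\HH^+$.

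In both cases $\rho$ is a $D$-equivariant projection onto $\HH^+$. We obtain (\ref{pi}) by composing $U^E\to\HH$, the map $\rho$, and the specialization $z_i\mapsto0$.

Now let $x=[a,y]$ with $x\in\g$ and $y\in U$. The element $Ey=D^{p^e-1}x$ lies in $\g$. Since $b$ has property $(P)$, there is $y_1\in\g$ with $Ey=Ey_1$. Replacing $y$ by $y-y_1$ changes $x$ by an element of $[a,\g]$. So we may assume that $y\in U^E$, and then $x\in\g^b$. Applying $\pi$ gives $\bar x=[\bar a,\pi(y)]$ in $U(\g_0)$. Property $(P)$ for $\bar a$ gives $\bar x\in[\bar a,\g_0]$. Therefore
$$x\in[a,\g^b]+[b,\g]\subset[a,\g].$$
\qed

Theorem \ref{T1} follows from Propositions \ref{reduction} and \ref{small}.

\medskip
\rem For $p\geq5$, the functor $\Phi$ takes its values in the Verlinde category, which has further simple objects. Those coming from blocks of odd size between $3$ and $p-2$ are not detected by a parity automorphism. This is where the induction stops, and we do not claim that $(P)$ always holds for these primes.

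\section{Proof of Theorem \ref{T3}: the case of simple Lie algebras.}

By Theorem \ref{T1}, we may assume that $p\geq5$. By the classification \cite{BW,PSt}, $\g$ is then classical, or one of the algebras $W_n,S_n,H_n,K_n$ of Cartan type, or the Melikian algebra of dimension $125$ with $p=5$. We refer to \cite{St2} for these algebras, and to \cite{Kr} for earlier work on their index. The classical case is covered by \cite{PSk}. In the other cases we check the hypothesis of Theorem \ref{T2}.

An element $t$ is toral if $t^{[p]}=t$. The first lemma lets us deform a single linear form. The deformation of tori that it uses is known; see \cite{PSk,FV}.

\begin{lemma}\label{deform}
Let $\h$ be a restricted Lie algebra. Consider the tuples $(t_1,\dots,t_s,\lambda)$, where the $t_i$ are commuting toral elements of $\h$ with span $\t$, and where $\lambda\in\h^*$ satisfies $\t\subset\h_\lambda\subset\h^{\t}$. Every such tuple lies on an irreducible variety of such tuples which dominates $\h^*$.
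\end{lemma}

\dem The scheme $T$ of commuting toral $s$-tuples is smooth. Indeed, if $x$ lifts a toral element across a square-zero extension of rings, then $x^{[p]}$ is a toral lift. A tuple is lifted one element at a time, inside the centralizer of the previous lifts, which is a direct summand.

A tangent vector to $T$ is a tuple $(v_i)$ with $v_i=(\ad t_i)^{p-1}v_i$ and $[t_i,v_j]=[t_j,v_i]$. The weight decomposition shows that $v_i=[t_i,v]$ for a unique $v\in[\t,\h]$.

Over the connected component of the given tuple, the $\t$-invariant linear forms make up a vector bundle $X$ of rank $\dim\h^{\t}$. So $X$ is irreducible of dimension $\dim\h$. The condition $\h_\lambda\subset\h^{\t}$ is open on $X$, since it says that $\lambda([\cdot,\cdot])$ is nondegenerate on $[\t,\h]$. Where it holds, a tangent vector to the fibre of $X\to\h^*$ has its components in $[\t,\h]\cap\h_\lambda=0$. Hence $X\to\h^*$ is dominant. \qed

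For such a tuple, the ideal $\h'=[\h,\h]$ contains $[\t,\h]$. So the stabilizer in $\h'$ of the restriction of $\lambda$ also commutes with $\t$.

Let $O$ be the algebra of polynomials in $n$ variables truncated by their $p$-th powers, and let $W_n=\operatorname{Der}O$. The algebras of Cartan type are restricted subalgebras of $W_n$.

\begin{lemma}\label{free}
Let $t_1,\dots,t_s\in W_n$ be commuting toral elements, linearly independent at the origin. Suppose that they kill a family of functions whose differentials have rank $n-s$ at the origin. If a nilpotent derivation $a$ commutes with the $t_i$ and kills these functions, then $a^p=0$.
\end{lemma}

\dem Choose $n-s$ of the functions with independent differentials. The derivations which kill them form a free $O$-module with basis $t_1,\dots,t_s$. Write $a=\sum\varphi_it_i$. Since $a$ commutes with the $t_j$, we have $t_j(\varphi_i)=0$. So $a^p=\sum\varphi_i^pt_i$, with $\varphi_i^p\in k$. Thus $a^p$ is both semisimple and nilpotent. \qed

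For each Cartan type we proceed in two steps. We first give one tuple as in Lemma \ref{deform}. We then attach to every nearby tuple some functions which depend regularly on it and are killed by the torus and by the stabilizer. The rank conditions of Lemma \ref{free} are open, so it is enough to check them at the first tuple. The two lemmas then give the hypothesis of Theorem \ref{T2}.

Write $n=s+m$, and call the variables $x_1,\dots,x_s,I_1,\dots,I_m$. Put
$$t_i=(1+x_i)\frac{\partial}{\partial x_i},\qquad \vartheta_i=\frac{dx_i}{1+x_i},\qquad \nu=\vartheta_1\wedge\cdots\wedge\vartheta_s\wedge dI_1\wedge\cdots\wedge dI_m.$$
Let $C\subset O$ be generated by the $I_j$, and let $\partial_j=\partial/\partial I_j$. The weight spaces of $O$ are the $Ce^\beta$, where $\beta\in\mathbb F_p^s$ and $e^\beta=\prod(1+x_i)^{\beta_i}$. Let $\Omega^i$ be the module of $i$-forms over $O$. Let $\int:\Omega^n\to k$ be the coefficient of the top monomial. Its kernel is $d\Omega^{n-1}$, and it gives perfect pairings between $\Omega^i$ and $\Omega^{n-i}$.

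\subsection*{Case of $W_n$.}

The dual of $W_n$ is $\Omega^1\otimes_O\Omega^n$, by the pairing $\langle\alpha\otimes\nu,a\rangle=\int\alpha(a)\nu$. Take $s=\lfloor n/2\rfloor+1$, so that $m=s-1$ or $m=s-2$. Choose generic vectors $A^0,\dots,A^m\in k^s$ and a generic scalar $c$, and put
$$A=A^0+\sum_jI_jA^j+cI_1^2A^1\in C^s,\qquad \alpha=\sum_iA_i\vartheta_i,\qquad\lambda_0=\alpha\otimes\nu.$$
The terms in $c$ are omitted if $m=0$. The form $\lambda_0$ is fixed by $\t$.

Let $a=e^\beta(\sum v_it_i+w)$ fix $\lambda_0$, where $\beta\neq0$, $v\in C^s$ and $w=\sum w_j\partial_j$ with $w_j\in C$. Put $h=v\cdot A$. The vanishing of the Lie derivative of $\lambda_0$ reads
\begin{equation}\label{W}
w(A)+h\beta+\Big(\beta\cdot v+\sum_j\partial_jw_j\Big)A=0,\qquad \partial_jh=v\cdot\partial_jA\quad(1\leq j\leq m).
\end{equation}

If $m=s-2$, the vectors $A,\partial_1A,\dots,\partial_mA,\beta$ form a basis of $C^s$. The first equation gives $w=0$, $h=0$ and $\beta\cdot v=0$. Then $v$ is orthogonal to this basis, so $a=0$.

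If $m=s-1$, the vectors $A,\partial_1A,\dots,\partial_mA$ form a basis. Write $\beta=b_0A+\sum b_j\partial_jA$. The equations (\ref{W}) give $w_j=-hb_j$ and $\beta\cdot v=b_0h+\sum b_j\partial_jh$, and then
$$h\Big(2b_0-\sum_j\partial_jb_j\Big)=0.$$
If $\beta=\sum\gamma_jA^j$, the second factor equals $(m+2)\gamma_0+2c\gamma_1$ at the origin. By genericity, this is nonzero for every $\beta\neq0$. So $h=0$, and again $a=0$.

Thus the stabilizer of $\lambda_0$ commutes with $\t$, and Lemma \ref{deform} applies. For a nearby tuple $(t'_i,\alpha'\otimes\nu)$, the stabilizer preserves the $n$-forms $\alpha'(t'_i)\nu$. So it kills the ratios $\alpha'(t'_i)/\alpha'(t'_1)$. At the first tuple these are the $A_i/A_1$, whose differentials have rank $m$.

\subsection*{Case of $K_n$, $n=2m+1$.}

Keep $s=m+1$, $\alpha$ and $\lambda_0$ from the previous case. We have
$$\frac{1+x_1}{A_1}\,\alpha=dx_1+\sum_{i\geq2}y_i\,dx_i,\qquad y_i=\frac{(1+x_1)A_i}{(1+x_i)A_1}.$$
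The $x_i$ and the $y_i-y_i(0)$ form a system of coordinates. After replacing $x_1$ by $x_1+\sum y_i(0)x_i$, the right-hand side is a standard contact form. So $K_n=[\kk,\kk]$, where $\kk$ is the algebra of derivations which preserve $O\alpha$.

The map $a\mapsto\alpha(a)$ is a bijection from $\kk$ onto $O$. Hence restriction identifies the $\kk$-module $O\alpha\otimes\nu$ with $\kk^*$. By the previous case, the stabilizer in $\kk$ of $\lambda_0|_{\kk}$ commutes with $\t$. We apply Lemma \ref{deform}, and the observation after it, to $\kk$. An element of $\kk$ which commutes with the $t'_i$ kills the ratios $\alpha(t'_i)/\alpha(t'_1)$. At the first tuple these are again the $A_i/A_1$.

\subsection*{Case of $H_n$, $n=2m$.}

Take $s=m$ and $\omega=\sum dI_i\wedge\vartheta_i$. This is a standard symplectic form in the coordinates $x_i$ and $I_i/(1+x_i)$. So $H_n=[\h,\h]$, where $\h$ is the restricted Lie algebra of Hamiltonian fields $X_f$, $f\in O$.

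Let $f_0=\sum c_iI_i$, with the $c_i$ linearly independent over $\mathbb F_p$. Since $\int f_0\nu=0$, the formula $\lambda_0(X_f)=\int f_0f\nu$ defines a $\t$-invariant linear form on $\h$. For $f$ of weight $\beta$,
$$\lambda_0([X_f,X_{f'}])=\pm(c\cdot\beta)\int ff'\nu.$$
Hence $\h_{\lambda_0}\subset\h^{\t}$. We apply Lemma \ref{deform}, and the observation after it, to $\h$.

Write $t'_i=X_{f_i}$ with $f_i(0)=0$. If $X_f$ commutes with $t'_i$, then $t'_i(f)$ is a constant. This constant is zero because $t'_i$ is semisimple. So $X_f$ kills the $f_i$. At the first tuple these are the $\pm I_i$.

\subsection*{Case of $S_n$, $n\geq3$.}

Take $m=\lfloor n/2\rfloor$. Replacing $I_1$ by $I_1/\prod(1+x_i)$ turns $\nu$ into the standard volume form. So $S_n$ consists of the derivations $a$ such that the contraction $i_a\nu$ is exact, and it contains $\t$. The pairing $\int\alpha\wedge i_a\nu$ identifies $S_n^*$ with the module of exact $2$-forms $\omega=d\alpha$.

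Suppose that $\omega$ has rank $2m$ at the origin, and let $\omega^{(m)}$ be its $m$-th divided power. Define $\zeta\in W_n$ by
$$i_\zeta\nu=\omega^{(m)}\quad(n\text{ odd}),\qquad\quad i_\zeta\omega=d(\omega^{(m)}/\nu)\quad(n\text{ even}).$$
The stabilizer of $\omega$ commutes with $\zeta$.

Take $\omega_0=\sum dA_i\wedge\vartheta_i$, where, for generic constants $c_i,c'_i$,
$$A=\Big(I_1,\dots,I_m,\sum_j(c_jI_j+I_j^2)\Big)\quad(n\text{ odd}),\qquad A_i=I_i+c_iI_i^2+c'_iI_i^3\quad(n\text{ even}).$$
Then $\zeta=\pm\sum\varphi_it_i$ with $\varphi_i\in C$. For $n$ odd, $\varphi=(-c_1-2I_1,\dots,-c_m-2I_m,1)$. For $n$ even, $\varphi_i=A_i''(A_i')^{-2}\prod_jA_j'$, where each $A_i$ is differentiated in $I_i$. In that case
$$\varphi_i(0)=2c_i,\qquad \partial_j\varphi_i(0)=4c_ic_j+\delta_{ij}(6c'_i-8c_i^2).$$
For both parities, the $\varphi_i(0)$ are linearly independent over $\mathbb F_p$, and the $d\varphi_i$ have rank $m$ at the origin. A derivation which commutes with $\zeta$ commutes with $\zeta^p=\pm\sum\varphi_i(0)^pt_i$, hence with $\t$. So Lemma \ref{deform} applies.

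Let $(t'_i,\omega)$ be a nearby tuple. The torus acts semisimply, so $\omega$ has an invariant primitive. Therefore $\omega(t'_i,t'_j)=0$. We deduce that $\zeta$ lies in the $O$-span of the $t'_i$. For $n$ odd, this is because the contraction of $\omega^{(m)}=i_\zeta\nu$ by the $m+1$ fields $t'_i$ is zero. For $n$ even, it is because this span is Lagrangian and $\omega(\zeta,t'_i)=t'_i(\omega^{(m)}/\nu)=0$.

The stabilizer of $\omega$ commutes with $\zeta$ and with the $t'_i$. So it kills the coefficients of $\zeta$ in the basis $(t'_i)$. At the first tuple these are the $\pm\varphi_i$.

\subsection*{Case of the Melikian algebra.}

Here $p=5$, and $\g$ has a nondegenerate invariant bilinear form \cite{Pr}. So the stabilizers $\g_\lambda$ are the centralizers of the elements of $\g$.

As a module over its subalgebra $W_2$, the algebra $\g$ is $O\oplus W_2\oplus W_2$, with the action on the first and last summands twisted by multiples of the divergence. So the torus spanned by $t_1,t_2$ has $25$ weights in $\g$, each of multiplicity $5$. The set of $x\in\g$ such that all generalized eigenspaces of $\ad x$ have dimension at most $5$ is therefore nonempty, and it is open. A $p$-nilpotent element $a$ commuting with such an $x$ preserves these spaces, so $(\ad a)^5=0$.

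\medskip
This completes the proof of Theorem \ref{T3}.

\end{document}
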